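# Cayley sum graphs with small independence number and large sets which are not sumsets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in every abelian group of order $n$ and for every $s$, a set of size $n^{1+o(1)}/s$ which meets $A+A$ whenever $|A|\ge s$. It follows that the largest subset of $\mathbb Z_p$ which is not a sumset misses $p^{1/2+o(1)}$ elements. This determines the exponent in a problem of Green; the previous upper exponent was $3/5$. We also show that a random subset of an arbitrary group of order $n$ is equidistributed on all product sets $AB$ with $|A|,|B|\gg\log n\log\log n$. This threshold is optimal.

**Keywords:** Sumsets; Cayley sum graphs; Entropy estimates; Chaining
**AMS MSC 2020:** 11B13, 05C25, 60E15

## 1. Introduction

A subset of a finite abelian group $G$ of order $n$ is a *sumset* if it equals $B+B$ for some $B\subset G$. Let $f(G)$ be the largest integer $f\le n$ such that every set with at least $n-f$ elements is a sumset. Green asked for the order of growth of $f(\mathbb Z_p)$, $p$ prime (see [1]).

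Behind this lies a question about graphs. In the Cayley sum graph of $D\subset G$, distinct $a,b$ are adjacent when $a+b\in D$. Degrees are at most $|D|$, so the independence number satisfies
$$\alpha\ge \frac{n}{|D|+1}. \tag{1.1}$$
Alon [1] conjectured that a suitable $D$ of any given size attains (1.1) up to a power of $\log n$. This would answer Green's question up to such a factor. Eigenvalue bounds only reach the order $n/\sqrt{|D|}$.

Let us review what is known, beginning with sparse sets $D$. Green proved $f(\mathbb Z_p)\gtrsim\log p$, and with Gowers he proved $f(\mathbb Z_p)\lesssim p^{2/3}\log^{1/3}p$. Alon [1] improved both bounds to
$$\sqrt{p/\log p}\ \lesssim\ f(\mathbb Z_p)\ \lesssim\ p^{2/3}\log^{-1/3}p. \tag{1.2}$$
Alon and Pham [2] showed that a random $D$ has $\alpha\le (n/|D|)^{3/2}$ up to logarithms, which gives $f(\mathbb Z_p)\le p^{3/5+o(1)}$. These are the best estimates known to us.

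For dense random sets the interest is in the logarithms. The clique number is $O(\log n\log\log n)$, and this is sharp for $\mathbb Z_2^d$; see Green [11], and Conlon, Fox, Pham and Yepremyan [9] for Cayley graphs of arbitrary groups. A stronger requirement is that every pair of large sets $A,B$ spans the expected number of edges. This is the random model of the Paley graph conjecture. Mrazović [16] proved it in all groups for sets of size $\log^{2+\varepsilon}n$. Konyagin and Shkredov [14] proved it in abelian groups for sets of size $\log^{1+\varepsilon}n$.

We show that (1.1) is attained up to a factor $n^{o(1)}$ in every abelian group. Consequently the exponent $1/2$ in (1.2) is the true one. This is our main result. In the dense case we obtain the optimal threshold $\log n\log\log n$ for all finite groups.

The proof in the dense case starts from the treatment of product sets in Meller's work on $L_q$-valued chaoses [15, Section 4], which develops a scheme of Adamczak, Latała and Meller. There one chooses a net of controlled size in the fibre over each point $x$ and integrates the counting measures of these nets in $x$. The nets may vary arbitrarily with $x$, because only averages enter the estimates. The resulting entropy bound is used for chaining over tensors $x\otimes t$, with the linear and bilinear increments treated separately.

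For the main result we work with a similar fibred measure. We iterate it along a chain of subgroups and use it to bound covering numbers from below. Such measures are known in pseudorandomness as block sources. The use of one hash function on all their blocks goes back to Chor and Goldreich [7] and to the leftover hash lemma [13]. That such tools can beat eigenvalue bounds was observed by Wigderson and Zuckerman [17]. For the dense case we follow the chaining scheme of [15], with convolution in place of the tensor product.

The results are stated in Section 2. Section 3 reduces the main theorem to special groups and special sets, and Section 4 treats these. Section 5 contains the decomposition needed in the dense case. The proofs are completed in Section 6. Quoted facts are gathered in the appendix, which is followed by a glossary.

## 2. Notation, convention and main results

We write $C$ for absolute constants, which may change from line to line, and $a\lesssim b$ for $a\le Cb$. Logarithms are natural, and $|v|_r$ is the $\ell_r$ norm. The symbols $H$, $I$ and $\mathrm{KL}$ denote entropy, mutual information and relative entropy. Throughout, $n\ge16$.

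A subset $D$ of an abelian group is *$s$-hitting* if every set with at least $s$ elements contains two distinct elements whose sum lies in $D$. Equivalently, its Cayley sum graph has $\alpha<s$. For $|G|=n$ put
$$\gamma(G)=\begin{cases}\sqrt{\log n\,\log\log n}&\text{if $G$ is cyclic},\\ \sqrt{\log n}\,\log\log n&\text{otherwise.}\end{cases}$$

**Theorem 2.1.** *Let $G$ be an abelian group of order $n$ and let $2\le s\le n$. There is an $s$-hitting set $D\subset G$ with*
$$|D|\le e^{C\gamma(G)}\,\frac ns .$$

**Corollary 2.2.** *Every abelian group $G$ of order $n$ satisfies $f(G)\le \sqrt n\,e^{C\gamma(G)}$. In particular, for primes $p$,*
$$f(\mathbb Z_p)=p^{1/2+o(1)}.$$

*Proof.* We use the counting argument of [1]. Let $s=\lceil\sqrt n\rceil$ and $m=\lceil s\log_2n\rceil$, and take $D$ from Theorem 2.1. It suffices to show that $f(G)<|D|+m$, so we may assume $|D|+m\le n$.

Fix $E_0\subset G\setminus D$ with $|E_0|=m$. The $2^m$ sets $G\setminus(D\cup E)$, $E\subset E_0$, are distinct and avoid $D$. If one of them equals $B+B$, then $|B|<s$. There are fewer than $n^s\le 2^m$ such sets $B$, so one of our sets is not a sumset. The last assertion now follows from the lower bound in (1.2). ∎

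**Remark 2.3.** The set $D$ is constructed deterministically. We do not reach the polylogarithmic factor conjectured by Alon, and we do not improve the exponent $3/2$ of [2] for *random* sets $D$.

Theorem 2.1 says nothing when $s$ is a power of $\log n$. In that range we use random sets, and commutativity is not needed.

**Theorem 2.4.** *Let $G$ be any group of order $n$. Let $(\xi_c)_{c\in G}$ be independent, centered and bounded by $1$ in absolute value. For $2\le s\le n$,*
$$\mathbb E\max_{|A|=|B|=s}\ \frac1{s^2}\Big|\sum_{a\in A,\,b\in B}\xi_{ab}\Big|\lesssim\sqrt{\frac{\log s\,\log(en/s)}{s}}. \tag{2.1}$$

**Corollary 2.5.** *Let $G$ be any group of order $n$ and let $\rho,\delta\in(0,1)$. Let $D$ contain each element independently with probability $\rho$. With probability at least $1-1/n$, all sets $A,B$ of size at least $C\delta^{-2}\log n\,\log(\delta^{-1}\log n)$ satisfy*
$$\left|\frac{|\{(a,b)\in A\times B: ab\in D\}|}{|A||B|}-\rho\right|\le\delta .$$

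*Proof.* Let $s$ be the stated threshold, rounded up. We may assume $s\le n$. Averaging over $s$-element subsets reduces the claim to $|A|=|B|=s$.

Take $\xi=1_D-\rho$. For large $C$ the expectation in (2.1) is at most $\delta/2$. Since $|1_A*1_B|_2\le s^{3/2}$, the maximum in (2.1) is a convex $s^{-1/2}$-Lipschitz function of $1_D$. By Theorem A.3 it exceeds $\delta$ with probability at most $e^{-s\delta^2/8}\le1/n$. ∎

**Remark 2.6.** For $G=\mathbb Z_2^d$ and $\rho=1/2$ there is, with high probability, a clique of size $c\log n\log\log n$ [11]. So for fixed $\delta<1/2$ the threshold cannot be lowered. For abelian groups, (2.1) is related through the Fourier transform to the restricted isometry property of random Fourier matrices. The bounds for that property were recently improved by an entropy potential argument in [6].

## 3. Reduction to regular sets in a tower of fields

Call an abelian group $G$ an *$(h,Q)$-group* if it has subgroups
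$$G=G_0\supset G_1\supset\dots\supset G_h=\{0\}$$
such that each $G_{i-1}/G_i$ is the additive group of a field $\mathbb F_i$ of order $q_i\le Q$. Every nontrivial elementary abelian group is the additive group of a field.

**Lemma 3.1.** *For every abelian group $G$ of order $n$ there is an $(h,Q)$-group $\tilde G$ such that each $s$-hitting set $\tilde D\subset\tilde G$ yields an $s$-hitting set $D\subset G$ with*
$$|D|/n\le4^h\,|\tilde D|/|\tilde G|.$$
*One can take $h\le5\sqrt{\log n}$ and $\log Q\le3\sqrt{\log n}$. If $G$ is cyclic, one can take any $h\ge1$ and $Q=2n^{1/h}$.*

*Proof.* Put $E=e^{\sqrt{\log n}}$. The decomposition into invariant factors gives $G=G'\times\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_r}$, where $G'$ has exponent at most $E$ and all $n_j>E$. In particular $r\le\sqrt{\log n}$.

Let $h_j=\lceil\log n_j/\log E\rceil$, so that $\sum_jh_j\le2\sqrt{\log n}$. Choose a prime $p_j\in[n_j^{1/h_j},2n_j^{1/h_j}]$ and set
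$$N_j=p_j^{h_j}\in[n_j,2^{h_j}n_j],\qquad \tilde G=G'\times\mathbb Z_{N_1}\times\dots\times\mathbb Z_{N_r}.$$
The factor $\mathbb Z_{N_j}$ has a chain of length $h_j$ with quotients of prime order $p_j\le2E$.

Write the exponent of $G'$ as a product of primes $\ell_1\cdots\ell_k$, where $k\le\log_2E$. The chain $G'\supset\ell_1G'\supset\ell_1\ell_2G'\supset\cdots$ has elementary abelian quotients. Refine each of them into quotients of order at most $E^2$, all but one of order at least $E$. The refined chain has length at most $\log_2E+\log n/\log E\le3\sqrt{\log n}$. Thus $\tilde G$ is an $(h,2E^2)$-group with $h\le5\sqrt{\log n}$, and $|\tilde G|\le2^hn$.

Let $\iota:G\to\tilde G$ be the injection which is the identity on $G'$ and uses the representatives $0,\dots,n_j-1$ in the other coordinates. A sum of two representatives lies in $[0,2N_j)$. Hence $\iota(a)+\iota(b)$ determines $a+b$ up to $2^r\le2^h$ possibilities. The set $D=\{a+b:\iota(a)+\iota(b)\in\tilde D\}$ has the required properties.

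For cyclic $G$ use the same argument with $G'$ trivial, $r=1$ and $h_1=h$. ∎

In the rest of this section and in Section 4, $G$ is an $(h,Q)$-group. For each $i$ and each coset $u$ of $G_{i-1}$ fix a representative $r_i(u)$. The *digit* $a_i\in\mathbb F_i$ of an element $a\in u$ is the class of $a-r_i(u)$ modulo $G_i$. The prefix $a_{<i}=(a_1,\dots,a_{i-1})$ determines the coset $a+G_{i-1}$ and is determined by it. So digits identify $G$, as a set, with $\mathbb F_1\times\dots\times\mathbb F_h$. Moreover
$$(a+b)_i=a_i+b_i+\kappa_i(a_{<i},b_{<i}), \tag{3.1}$$
where the carry $\kappa_i$ is the class of $r_i(u)+r_i(v)-r_i(u+v)$ for $a\in u$, $b\in v$.

For $A\subset G$ and a prefix $u$ of length $i-1$, define the fibre
$$A_u=\{a_i: a\in A,\ a_{<i}=u\}\subset\mathbb F_i.$$
Given $\mathbf t=(t_1,\dots,t_h)$, a nonempty set $A$ is *$\mathbf t$-regular* if, for each $i$, all its nonempty fibres in $\mathbb F_i$ have exactly $t_i$ elements. The uniform measure on such a set is the fibred measure of the introduction: each digit is uniform on the fibre over the previous ones.

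Put $K=1+\lfloor\log_2Q\rfloor$. A *profile* is a sequence $\mathbf t$ with $t_i\in\{1,2,4,\dots\}$ and $t_i\le q_i$. There are at most $K^h$ profiles. The next lemma is the standard regularization of a tree.

**Lemma 3.2.** *Every nonempty $A\subset\mathbb F_1\times\dots\times\mathbb F_h$ contains a $\mathbf t$-regular set for some profile with $t_1\cdots t_h\ge|A|/(2K)^h$.*

*Proof.* We use induction on $h$, the case $h=0$ being trivial. For some power of two $t_h$, the prefixes $u$ of length $h-1$ with $t_h\le|A_u|<2t_h$ carry at least $|A|/K$ points. There are at least $|A|/(2Kt_h)$ such prefixes. Apply the induction hypothesis to the set of these prefixes, and keep $t_h$ points over each prefix that remains. ∎

## 4. Coupling of two fibred measures

We first work in a single fibre. Let $\mathbb F$ be a field of order $q$.

**Lemma 4.1.** *For every real $v\in[1,q]$ there is $P\subset\mathbb F$ with $|P|\ge v$ and $|P+P|\le4v$.*

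*Proof.* Identify $\mathbb F$ additively with $\mathbb Z_p^r$. Choose $0\le j<r$ with $p^j\le v\le p^{j+1}$, and put $k=\lceil v/p^j\rceil$. The set $P=\mathbb Z_p^j\times\{0,\dots,k-1\}\times\{0\}^{r-j-1}$ satisfies $v\le|P|\le2v$ and $|P+P|\le2|P|$. ∎

For nonempty $U,P\subset\mathbb F$ and $\lambda\in\mathbb F^*$, let $X$ and $Z$ be independent and uniform on $U$ and $P$. Denote by $e(U,P,\lambda)$ the total variation distance between the law of $\lambda X+Z$ and the uniform law on $\mathbb F$. The following is a form of the leftover hash lemma [13].

**Lemma 4.2.** *If $\lambda$ is uniform on $\mathbb F^*$, then*
$$\mathbb E\,e(U,P,\lambda)\le\frac12\sqrt{\frac{q/|P|-1}{|U|}}.$$

*Proof.* Fix a nontrivial additive character $\chi$. Put $\varphi_U(\zeta)=\mathbb E\chi(\zeta X)$ and $\varphi_P(\zeta)=\mathbb E\chi(\zeta Z)$. The Cauchy–Schwarz inequality and Parseval's identity give
$$4e(U,P,\lambda)^2\le\sum_{\zeta\ne0}|\varphi_U(\lambda\zeta)|^2|\varphi_P(\zeta)|^2 .$$
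For $\zeta\ne0$ the element $\lambda\zeta$ is uniform on $\mathbb F^*$, so
$$\mathbb E|\varphi_U(\lambda\zeta)|^2=\frac{q/|U|-1}{q-1}\le\frac1{|U|}.$$
Finally $\sum_{\zeta\ne0}|\varphi_P(\zeta)|^2=q/|P|-1$, and Jensen's inequality concludes the proof. ∎

A separate multiplier at each level would cost a factor close to $|G|$. The point of the next proposition is that one random parameter serves all levels and all fibres.

**Proposition 4.3.** *For every profile $\mathbf t$ there is a set $D_{\mathbf t}\subset G$ with*
$$|D_{\mathbf t}|\le hQ\,(16h^2)^h\,\frac{|G|}{t_1\cdots t_h}$$
*which meets $A+B$ for any two $\mathbf t$-regular sets $A,B$.*

*Proof.* Take $P_i\subset\mathbb F_i$ from Lemma 4.1 with $v=\min(q_i,4h^2q_i/t_i)$. Then $|P_i+P_i|\le16h^2q_i/t_i$. Either $P_i=\mathbb F_i$ or $q_i/|P_i|\le t_i/(4h^2)$. In both cases Lemma 4.2 gives
$$\mathbb E\,e(U,P_i,\lambda)\le\frac1{4h}\qquad\text{for all }U\subset\mathbb F_i,\ |U|=t_i. \tag{4.1}$$

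For each $i$, divide $[0,1)$ into $q_i-1$ equal half-open intervals, labelled by the elements of $\mathbb F_i^*$. Let $\lambda_i(\omega)$ be the label of the interval containing $\omega$. The sequence $(\lambda_i(\omega))_{i\le h}$ takes at most $hQ$ values. If $\omega$ is uniform, then each $\lambda_i(\omega)$ is uniform on $\mathbb F_i^*$. Define
$$D_{\mathbf t}=\bigcup_{\omega\in[0,1)}\big\{c\in G:\ -\lambda_i(\omega)c_i\in P_i+P_i\ \text{ for all }i\le h\big\}.$$
This set has the required size.

Now fix $\mathbf t$-regular sets $A,B$ and a value of $\omega$, and write $\lambda_i=\lambda_i(\omega)$. We construct random elements $X\in A$ and $Y\in B$ digit by digit.

Suppose that $X_{<i}=u$ and $Y_{<i}=v$ have been chosen, and let $\kappa=\kappa_i(u,v)$. Let $(X_i,Z)$ be uniform on $A_u\times P_i$ and let $(Y_i,Z')$ be uniform on $B_v\times P_i$. The uniform law on $\mathbb F_i$ is invariant under translation and reflection. Hence the laws of
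$$\lambda_iX_i+Z\qquad\text{and}\qquad-(\lambda_iY_i+Z'+\lambda_i\kappa)$$
are within total variation distance $e(A_u,P_i,\lambda_i)+e(B_v,P_i,\lambda_i)$. Couple $(X_i,Z)$ with $(Y_i,Z')$ so that these two variables differ with at most this probability. When they agree, (3.1) gives
$$-\lambda_i(X+Y)_i=Z+Z'\in P_i+P_i .$$
We continue to level $i+1$ whether or not they agree.

Given $(X_{<i},Y_{<i})$, the digit $X_i$ is uniform on $A_{X_{<i}}$. Therefore $X$ is uniform on $A$ for every $\omega$, and likewise $Y$ is uniform on $B$. Only their joint law depends on $\omega$. Consequently
$$\mathbb P(X+Y\notin D_{\mathbf t})\le\sum_{i=1}^h\Big(\frac1{|A|}\sum_{a\in A}e\big(A_{a_{<i}},P_i,\lambda_i(\omega)\big)+\frac1{|B|}\sum_{b\in B}e\big(B_{b_{<i}},P_i,\lambda_i(\omega)\big)\Big).$$
By (4.1) the right-hand side has integral at most $1/2$ over $\omega\in[0,1)$. So for some $\omega$ we have $X+Y\in D_{\mathbf t}$ with positive probability. ∎

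## 5. Main Decomposition Lemma

In this section $G$ is any group of order $n$, and $\Theta=(A,B)$ is a random pair of $s$-element subsets. Put
$$x=1_A/s,\qquad y=1_B/s,\qquad\Lambda=\log(en/s).$$
We decompose the law of $\Theta$ into pieces on which the linear increments of $x*y$ are small. The size of a decomposition is measured by mutual information, as in [3].

For a law $\pi$ on pairs, let $x_\pi=\mathbb E_\pi x$ and $y_\pi=\mathbb E_\pi y$. These are probability vectors with entries at most $1/s$. With $\mathfrak u$ the uniform law on $G$, define the convex function
$$\Psi(\pi)=\mathrm{KL}(x_\pi\|\mathfrak u)+\mathrm{KL}(y_\pi\|\mathfrak u)\in[0,2\Lambda].$$
All auxiliary random variables below take finitely many values. For such a variable $W$, let $\pi_W$ be the conditional law of $\Theta$ given $W$, and put $\psi(W)=\mathbb E\Psi(\pi_W)$. We say that $W'$ *refines* $W$ if $W$ is a function of $W'$. In that case $\psi(W')\ge\psi(W)$.

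Call $\pi$ *$t$-stable* if, for all $\pi'\ll\pi$,
$$\mathrm{KL}(x_{\pi'}\|x_\pi)+\mathrm{KL}(y_{\pi'}\|y_\pi)\le t^{-1}\,\mathrm{KL}(\pi'\|\pi). \tag{5.1}$$
This is a strong data processing inequality. Call $W$ $t$-stable if all values of $\pi_W$ are.

**Lemma 5.1.** *For every $t>0$, every $W$ has a $t$-stable refinement $W'$ with*
$$I(\Theta;W'\mid W)\le t\big(\psi(W')-\psi(W)\big).$$

*Proof.* We work conditionally on $W$, so let $\Theta$ have law $\pi_0$. Put $\phi=H+t\Psi$. Among all finite mixtures $\pi_0=\sum_j\alpha_j\pi_j$ with $\alpha_j>0$, choose one maximizing $\sum_j\alpha_j\phi(\pi_j)$. It exists because the convex hull of the graph of $\phi$ is compact. Let $W'$ record $W$ and the index $j$. Comparison with the trivial mixture gives the stated inequality.

Let $\pi=\pi_j$ and $\pi'\ll\pi$. For small $\eta>0$ write $\pi=\eta\pi'+(1-\eta)\pi''$. By maximality, $\eta\phi(\pi')+(1-\eta)\phi(\pi'')\le\phi(\pi)$. Express the Jensen gaps of $H$ and $\Psi$ by relative entropies, and drop a nonnegative term. We get
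$$t\eta\big(\mathrm{KL}(x_{\pi'}\|x_\pi)+\mathrm{KL}(y_{\pi'}\|y_\pi)\big)\le\eta\,\mathrm{KL}(\pi'\|\pi)+(1-\eta)\,\mathrm{KL}(\pi''\|\pi).$$
The last term is $O(\eta^2)$. Dividing by $\eta$ and letting $\eta\to0$ proves (5.1). ∎

**Lemma 5.2.** *If $\pi$ is $t$-stable, then for every $v\in\mathbb R^G$,*
$$\mathbb E_\pi|(x-x_\pi)*v|_2^2\le|v|_2^2/t,\qquad\mathbb E_\pi|v*(y-y_\pi)|_2^2\le|v|_2^2/t .$$

*Proof.* Fix $w\in\mathbb R^G$ and let $F=\langle x-x_\pi,w\rangle$. Apply (5.1) to $\pi'=(1+\eta F)\pi$ and compare the terms of order $\eta^2$. This gives
$$\sum_{a:\,x_\pi(a)>0}\frac{(\mathbb E_\pi Fx(a))^2}{x_\pi(a)}\le\frac{\mathbb E_\pi F^2}t .$$
Since $\mathbb E_\pi F^2=\sum_aw(a)\,\mathbb E_\pi Fx(a)$, the Cauchy–Schwarz inequality yields $\mathbb E_\pi F^2\le t^{-1}\sum_ax_\pi(a)w(a)^2$. Take $w(a)=v(a^{-1}c)$ and sum over $c\in G$. The second inequality is proved in the same way. ∎

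For the bilinear increments we need a stronger norm. Let $T_v$ be left convolution by $v$ on $\mathbb R^G$, and put
$$\|v\|_{(r)}=\big(n^{-1}\operatorname{Tr}|T_v|^r\big)^{1/r}.$$
Then $\|v\|_{(2)}=|v|_2$ and $\|v\|_{(\infty)}\le|v|_1$. Fix $k=\lceil\log s\rceil+1$ and write $\|\cdot\|=\|\cdot\|_{(2k)}$. Hölder's inequality for Schatten norms gives
$$|v*w|_2\le\|v\|\,\|w\|_{(2k/(k-1))}\le\|v\|\,|w|_2^{1-1/k}|w|_1^{1/k}.$$
As $s^{1/k}\le e$, it follows that
$$|v*w|_2\lesssim\|v\|\,(|w|_2+1/s)\qquad\text{whenever }|w|_1\le2. \tag{5.2}$$

Let $a_1,\dots,a_t$ be independent with common law $z$ on $G$. Symmetrization and Theorem A.2 give
$$\mathbb E\Big\|\frac1t\sum_{i\le t}\delta_{a_i}-z\Big\|\le\frac\sigma{\sqrt t},\qquad\sigma=2\sqrt{2k}. \tag{5.3}$$
This is Maurey's sampling method, applied to convolutions by Croot and Sisask [10].

Put $\tau_l=16^l$. Sampling alone bounds each term of the series below by $C\Lambda$. We need this bound for the whole sum. The absorption step in the proof is in the spirit of van Handel's contraction principle [12].

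**Lemma 5.3.** *There are random vectors $\hat x_l$, $l\ge0$, such that $\|x-\hat x_l\|\le4\sigma/\sqrt{\tau_l}$ almost surely and*
$$\sum_{l\ge0}I(\Theta;\hat x_l)/\tau_l\lesssim\Lambda .$$

*Proof.* Call $\hat x$ *admissible at level $l$* if $\|x-\hat x\|\le4\sigma/\sqrt{\tau_l}$ almost surely. Let $r_l$ be the infimum of $I(\Theta;\hat x)$ over such $\hat x$. Then $r_l\le H(\Theta)$, and it suffices to prove $\sum_lr_l/\tau_l\lesssim\Lambda$.

Repeated use of Lemma 5.1 gives $64\tau_l$-stable variables $S_l$ with $I(\Theta;S_l)\le\sum_{j\le l}64\tau_jd_j$. Here $d_j\ge0$ are the successive increments of $\psi$, so $\sum_jd_j\le2\Lambda$. Hence
$$\sum_lI(\Theta;S_l)/\tau_l\lesssim\Lambda. \tag{5.4}$$

Fix $l$, and write $S=S_l$ and $t=\tau_l$. Let $\hat x$ be admissible at level $l+1$, realized conditionally independently of $S$ given $\Theta$. Put $W=(S,\hat x)$, $x_W=\mathbb E[x\mid W]$ and $x_S=\mathbb E[x\mid S]$. Both $x$ and $x_W$ lie within $\sigma/\sqrt t$ of $\hat x$, so $\|x-x_W\|\le2\sigma/\sqrt t$.

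By (5.3), a sample of size $t$ from $x_W$ has its empirical measure within $2\sigma/\sqrt t$ of $x_W$ with probability at least $1/2$. Given $W$, and independently of $\Theta$, draw a sample $\mathbf a$ conditioned on this event. Its empirical measure is admissible at level $l$.

For laws $\mu,\nu$ and an event $E$ with $\mu(E)\ge1/2$, we have
$$\mathrm{KL}(\mu(\cdot\mid E)\|\nu)\le2\,\mathrm{KL}(\mu\|\nu)+2.$$
Indeed, splitting the sum over $E$ and its complement shows that $\mathrm{KL}(\mu\|\nu)\ge\mu(E)\,\mathrm{KL}(\mu(\cdot\mid E)\|\nu)-\log2$. Using this and then (5.1), we obtain
$$\begin{aligned}
I(\Theta;\mathbf a\mid S)\le I(W;\mathbf a\mid S)&\le\mathbb E\,\mathrm{KL}\big(\mathrm{law}(\mathbf a\mid W)\,\big\|\,x_S^{\otimes t}\big)\le2t\,\mathbb E\,\mathrm{KL}(x_W\|x_S)+2\\
&\le\tfrac1{32}I(\Theta;\hat x\mid S)+2\le\tfrac1{32}I(\Theta;\hat x)+2 .
\end{aligned}$$
Therefore $r_l\le I(\Theta;S_l)+r_{l+1}/32+2$. Divide by $\tau_l$, sum over $l$ and use (5.4):
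$$\sum_l\frac{r_l}{\tau_l}\le C\Lambda+\frac12\sum_l\frac{r_{l+1}}{\tau_{l+1}}.$$
The series converges, so the last term can be absorbed on the left. ∎

## 6. Proofs of the main results

*Proof of Theorem 2.1.* Take $\tilde G$ from Lemma 3.1. If $G$ is cyclic, choose $h=\lceil\sqrt{\log n/\log\log n}\,\rceil$. In both cases
$$\log Q+h\log(2hK)\lesssim\gamma(G).$$
It is therefore enough to find an $s$-hitting set $\tilde D\subset\tilde G$ with
$$|\tilde D|\le4hQ\,(32h^2K^3)^h\,|\tilde G|/s. \tag{6.1}$$
If $s\le K^h$, take $\tilde D=\tilde G$. Otherwise let $\tilde D$ be the union of the sets $D_{\mathbf t}$ of Proposition 4.3 over all profiles with
$$t_1\cdots t_h\ge\frac s{4K^h(2K)^h}. \tag{6.2}$$
There are at most $K^h$ profiles, so (6.1) holds.

Let $A\subset\tilde G$ with $|A|\ge s$. Split $A$ into $K^h+1$ disjoint parts, each of size at least $\lfloor s/(K^h+1)\rfloor\ge s/(4K^h)$. By Lemma 3.2, each part contains a regular set whose profile satisfies (6.2). Two of these regular sets have the same profile $\mathbf t$. By Proposition 4.3 their sum meets $D_{\mathbf t}$. They are disjoint, so $A$ contains two distinct elements with sum in $\tilde D$. ∎

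*Proof of Theorem 2.4.* Let $\Theta=(A,B)$ be a pair attaining the maximum in (2.1), chosen as a measurable function of $\xi$. In the notation of Section 5, we have to estimate $\mathbb E|\langle\xi,x*y\rangle|$. All auxiliary variables are taken conditionally independent of $\xi$ given $\Theta$.

Let $L$ be the least integer with $\tau_L\ge s$, so that $L\lesssim\log s$. Start from a constant $W_{-1}$. For $0\le l\le L$, take $\hat x_l$ from Lemma 5.3, conditionally independent of $W_{l-1}$ given $\Theta$. Let $W_l$ be the $\tau_l$-stable refinement of $(W_{l-1},\hat x_l)$ given by Lemma 5.1. Finally put $W_{L+1}=(W_L,\Theta)$.

Write $I_l=1+I(\Theta;W_l)$. For $l\le L$ the chain rule gives
$$I_l\le1+\sum_{j\le l}\Big(I(\Theta;\hat x_j)+\tau_j\big(\psi(W_j)-\psi(W_{j-1})\big)\Big).$$
Also $I_{L+1}=1+H(\Theta)\le1+2s\Lambda$. Together with Lemma 5.3 this yields
$$\sum_{l=0}^{L+1}I_l/\tau_l\lesssim\Lambda. \tag{6.3}$$

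Let $x_l=\mathbb E[x\mid W_l]$ and $y_l=\mathbb E[y\mid W_l]$, and denote their increments by $\Delta x_l$ and $\Delta y_l$. Then $x*y=\sum_{l=0}^{L+1}V_l$, where $V_0=x_0*y_0$ and
$$V_l=\Delta x_l*y_{l-1}+x_{l-1}*\Delta y_l+\Delta x_l*\Delta y_l,\qquad l\ge1.$$
All $x_l$ and $y_l$ are probability vectors of Euclidean norm at most $s^{-1/2}$. In particular $|V_0|_2\le s^{-1/2}$.

For the linear increments, apply Jensen's inequality and then Lemma 5.2, conditionally on $W_{l-1}$:
$$\mathbb E|\Delta x_l*y_{l-1}|_2^2\le\mathbb E|(x-x_{l-1})*y_{l-1}|_2^2\le\frac1{s\tau_{l-1}}.$$
The same bound holds for $x_{l-1}*\Delta y_l$.

For the bilinear increment, note that $\hat x_{l-1}$ is a function of $W_{l-1}$. Hence both $x_l$ and $x_{l-1}$ lie within $4\sigma/\sqrt{\tau_{l-1}}$ of it, and $\|\Delta x_l\|\lesssim\sqrt{k/\tau_l}$ almost surely. By (5.2),
$$\mathbb E|\Delta x_l*\Delta y_l|_2^2\lesssim\frac k{\tau_l}\big(\mathbb E|\Delta y_l|_2^2+s^{-2}\big).$$
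Martingale increments are orthogonal, so $\sum_l\mathbb E|\Delta y_l|_2^2\le1/s$. Altogether,
$$\sum_{l=0}^{L+1}\tau_l\,\mathbb E|V_l|_2^2\lesssim\frac{L+1}s+\frac ks+\frac{k(L+1)}{s^2}\lesssim\frac{\log s}s. \tag{6.4}$$

Each $V_l$ is a function of $W_l$, and $I(\xi;W_l)\le I(\Theta;W_l)$. Fact A.1, the Cauchy–Schwarz inequality, (6.3) and (6.4) now give
$$\mathbb E|\langle\xi,x*y\rangle|\lesssim\sum_{l=0}^{L+1}\sqrt{I_l\,\mathbb E|V_l|_2^2}\lesssim\sqrt{\frac{\Lambda\log s}s}. \qquad ∎$$

## A. Appendix

The first fact is a standard information bound (cf. [3]).

**Fact A.1.** *Let $\xi$ be as in Theorem 2.4. Let the vector $V$ be a function of a variable $W$ with finitely many values. Then*
$$\mathbb E|\langle\xi,V\rangle|\le2\sqrt{(1+I(\xi;W))\,\mathbb E|V|_2^2}.$$

*Proof.* By Hoeffding's lemma, $\mathbb Ee^{\langle\xi,v\rangle}\le e^{|v|_2^2/2}$ for every fixed $v$. Hence $\mathbb Ee^{\langle\xi,v\rangle^2/4}\le\sqrt2$ when $|v|_2\le1$. Put $U=V/|V|_2$, with $U=0$ if $V=0$. The Donsker–Varadhan inequality, applied to the joint law of $(\xi,W)$ and the product of its marginals, gives
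$$\tfrac14\,\mathbb E\langle\xi,U\rangle^2\le I(\xi;W)+\log\sqrt2.$$
Now use the Cauchy–Schwarz inequality. ∎

**Theorem A.2** (noncommutative Khintchine inequality, see [5]). *Let $U_1,\dots,U_t$ be unitary $n\times n$ matrices and let $\varepsilon_i$ be independent random signs. For every integer $k\ge1$,*
$$\mathbb E\,n^{-1}\operatorname{Tr}\Big|\sum_i\varepsilon_iU_i\Big|^{2k}\le(2kt)^k .$$

**Theorem A.3** ([4, Theorem 6.10]). *Let $Z$ have independent coordinates in $[0,1]$, and let $F$ be convex and $1$-Lipschitz for the Euclidean norm. For $u>0$,*
$$\mathbb P\big(F(Z)>\mathbb EF(Z)+u\big)\le e^{-u^2/2}.$$

The chain rule and the data processing inequality for mutual information can be found in [8].

## B. Glossary

- $f(G)$: the largest $f$ such that all sets missing at most $f$ elements are sumsets.
- $s$-hitting set: a set whose Cayley sum graph has no independent set of size $s$.
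- $\gamma(G)$: the exponent of the loss in Theorem 2.1.
- $(h,Q)$-group: a group with a chain of $h$ quotients that are fields of order at most $Q$.
- $a_i$, $a_{<i}$, $A_u$: digit, prefix and fibre.
- $\mathbf t$, $K$: a profile of fibre sizes, and $1+\lfloor\log_2Q\rfloor$.
- $e(U,P,\lambda)$: the distance of $\lambda X+Z$ from the uniform law.
- $\Lambda$, $\tau_l$: $\log(en/s)$ and $16^l$.
- $\Psi$, $\psi$: the entropy potential and its mean over conditional laws.
- $\|v\|$: the normalized Schatten $2k$-norm of convolution by $v$.
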